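\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\Ee}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Rr}{\mathbb R}
\newcommand{\Zz}{\mathbb Z}
\newcommand{\inv}{^{-1}}
\newcommand{\e}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\claim}[1]{\medskip\noindent{\bf Claim #1.}\ }

\begin{document}

\title{Equilibrium measures and approximate subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a finite subset of an arbitrary group, with $|XX\inv X|\le K|X|$. We show that $X$ is covered by $\exp((\log K)^{3+o(1)})$ cosets of a finite-by-nilpotent subgroup whose finite part lies in a small power of $X\inv X$. With $\exp(O(\log^4K))$ cosets, the finite part lies in $(X\inv X)^2$. This gives quasi-polynomial bounds in theorems of Hrushovski and of Breuillard, Green and Tao. It follows that a group of growth at most $n^{(\log n)^{1/2-\epsilon}}$ is virtually nilpotent. The proof replaces the Lie model by the orbit of a measure that maximizes a free energy.
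\end{abstract}

\maketitle

\section{Introduction}

A finite set that is nearly closed under multiplication should owe this to a finite subgroup, or to nilpotence. Hrushovski \cite{H} found a way to see this in an arbitrary group, by attaching a Lie group to a limit of such sets. He deduced \cite[Theorem 1.1]{H} that if $|XX\inv X|\le K|X|$, then $(X\inv X)^2$ contains a long chain of large subsets, which multiply and commute like small balls in a Lie group. Building on his work, Breuillard, Green and Tao \cite{BGT} proved that $X$ is covered by a bounded number of cosets of a finite-by-nilpotent group.

Both proofs use logical compactness and the theory surrounding Hilbert's fifth problem. They give no explicit bound on the number of cosets in terms of $K$, and to our knowledge none has been found since. For groups of bounded exponent, the question was raised again recently in \cite{JKR}. Here we obtain quasi-polynomial bounds for all groups.

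Throughout, $C$ denotes a large absolute constant, whose value may change between occurrences. In the next four statements $G$ is any group, $K\ge16$, and $X\subseteq G$ is a nonempty finite set with
\[
|XX\inv X|\le K|X|.
\]
Two sets are \emph{$R$-commensurable} if each is covered by at most $R$ right translates of the other. Hrushovski's theorem takes the following form.

\begin{thm}\label{chain}
Let $R=\exp(C\log^4K)$. There is an infinite chain $(X\inv X)^2\supseteq X_1\supseteq X_2\supseteq\cdots$ such that $X\inv X$ and $X_1$ are $R$-commensurable, and for all $m,n\ge1$:
\begin{enumerate}
\item $1\in X_n=X_n\inv$;
\item $X_{n+1}X_{n+1}\subseteq X_n$;
\item $X_n$ is covered by at most $R$ translates of $X_{n+1}$;
\item $[g,h]\in X_{n+m}$ for all $g\in X_n$, $h\in X_m$.
\end{enumerate}
\end{thm}

The chain is eventually constant, and its last term is a finite subgroup. This leads to the structure theorem. Write $\mathcal P(w_1,\dots,w_m;M_1,\dots,M_m)$ for the set of values of words in which the letters $w_j^{\pm1}$ occur at most $M_j$ times in total, for each $j$.

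\begin{thm}\label{four}
There are subgroups $H\trianglelefteq\Gamma\le G$ with $H\subseteq(X\inv X)^2$ such that:
\begin{enumerate}
\item $X$ is covered by $\exp(C\log^4K)$ left cosets of $\Gamma$;
\item $\Gamma/H$ is nilpotent, of class at most $C\log^4K\,\log\log K$;
\item $(X\inv X)^2$ contains a coset nilprogression $\mathcal P(w_1,\dots,w_m;M_1,\dots,M_m)H$, with $w_j\in\Gamma$ and $m\le C\log^4K$, of size at least $\exp(-C\log^8K\,\log\log K)|X|$.
\end{enumerate}
\end{thm}

If $H$ is given a little more room, the exponent drops.

\begin{thm}\label{three}
There are subgroups $H\trianglelefteq\Gamma\le G$ such that $X$ is covered by
\[
\exp\bigl(C\log^3K\,(\log\log K)^4\bigr)
\]
left cosets of $\Gamma$, the group $\Gamma/H$ is nilpotent of class at most $C\log^4K\,(\log\log K)^5$, and $H\subseteq(X\inv X)^n$ for some $n\le C\log\log K$.
\end{thm}

\begin{cor}\label{exponent}
If every element of $(X\inv X)^2$ has order at most $m$, then $X$ is covered by $\exp(C\log^4K\,\log 2m)$ left cosets of a subgroup contained in $(X\inv X)^2$.
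\end{cor}

Explicit bounds were known for special classes of groups, such as linear groups of fixed dimension \cite{BGTlin,PS} and residually nilpotent groups \cite{To}. The exponent $4$ is the one in Sanders's Bogolyubov--Ruzsa lemma for Abelian groups \cite{Sa}. Stronger results are now available in the Abelian case; see \cite{GGMT,Fei,HKL}.

For general groups a polynomial bound is impossible, as Eberhard observed (see \cite{BGTsurvey}). Example \ref{lower} shows that $K^{(\log\log K)/C}$ cosets may be needed. We do not know whether $K^{C\log\log K}$ cosets always suffice, and Theorem \ref{three} falls short of this. Also, \cite{BGT} obtains nilpotency class $O(\log K)$, which is smaller than ours, with an unspecified number of cosets.

For balls in a Cayley graph the method gives more.

\begin{thm}\label{growth}
Let $S$ be a finite symmetric generating set of a group $G$, with $1\in S$. Let $d\ge2$, and suppose that $|S^n|\le n^d|S|$ for a single $n\ge\exp(Cd^2\log^3d)$. Then $G$ has a normal subgroup $N\subseteq S^n$ such that $G/N$ has a nilpotent subgroup of index at most $\exp(Cd^2\log^3d)$ and class at most $Cd^2\log^3d$. In particular, $G$ is virtually nilpotent.
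\end{thm}

Thus a group that is not virtually nilpotent satisfies
\[
|S^n|\ge n^{(\log n)^{1/2}/(C(\log\log n)^{3/2})}\qquad(n\ge C).
\]
The quantitative form of Gromov's theorem \cite{Gr} due to Shalom and Tao \cite{ST} gives $n^{(\log\log n)^{1/C}}$. Grigorchuk's gap conjecture (see \cite{Gri}) predicts $\exp(n^{1/C})$, which we do not reach.

We now describe the proof. In \S\ref{measure} we choose a probability measure $\mu$ on $G$ that maximizes entropy minus a left-invariant attractive energy. Every translate $g\mu$ is again a maximizer, and solves the same nonlinear equation. In \S\ref{stab} we draw two consequences from this equation: many translates are close to $\mu$, and those which are close differ from $\mu$ essentially in a space of dimension $O(\log^2K)$. In \S\ref{charts} we record how $g$ moves $\mu$ and how it rotates this space. In these coordinates multiplication is addition, up to a quadratic error. Theorems \ref{chain} and \ref{four} follow in \S\ref{nil}. Theorem \ref{three} is proved in \S\ref{smooth}, and Theorem \ref{growth} in \S\ref{slow}.

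Several ingredients have well-known ancestors. An entropy extremizer is central to \cite{GGMT}, though the functional there is different. Finding almost periods by sampling is due to Croot and Sisask \cite{CS}, and our accounting by mutual information resembles correlation rounding \cite{RT}. The linearization is a Lyapunov--Schmidt reduction. The contraction of commutators goes back to Jordan, Bieberbach and Zassenhaus, and is used here as in \cite{Gl,BGT}. The choice of generators in \S\ref{nil} is a variant of Gromov's short bases \cite{Grflat}.

\subsection{Conventions and standard facts}\label{basic}

We put $[g,h]=ghg\inv h\inv$. The group acts on functions and measures by $(gf)(x)=f(g\inv x)$. All vector spaces are real.

Ruzsa's triangle inequality states that $|U||VW|\le|VU\inv||UW|$. Apply it with $V=ZZ\inv$ and $U=Z\inv$, where $Z$ is $X$ or $X\inv$. By induction, if $|XX\inv X|\le K|X|$, then
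\begin{equation}\label{ruzsa}
\text{an alternating product of $n$ factors $X,X\inv$ has size at most }K^{n-1}|X|.
\end{equation}
Ruzsa's covering lemma states that $U$ is covered by $|UW|/|W|$ left translates of $WW\inv$. In a normed space of dimension $D$, an $s$-separated subset of a ball of radius $t$ has at most $(1+2t/s)^D$ points.

For probability measures on a countable set, $\Ent$ is the Shannon entropy and $\KL(\nu\|\mu)=\sum\nu\log(\nu/\mu)$. The latter is jointly convex, lower semicontinuous, and at least $\|\sqrt\nu-\sqrt\mu\|_2^2$. Writing $\ip\nu h=\sum\nu(x)h(x)$, we have the Gibbs inequalities
\begin{equation}\label{gibbs}
\Ent(\nu)+\ip\nu h\le\log\sum_xe^{h(x)},\qquad \ip\nu h\le\KL(\nu\|\mu)+\log\ip\mu{e^h}.
\end{equation}

\section{An equilibrium measure}\label{measure}

The following setting covers all our applications.

\begin{defn}
Let $\lambda\ge2$. A \emph{$\lambda$-system} $(X,B,\varphi)$ consists of a finite set $X\ni1$, a finite symmetric set $B$, and a function $\varphi:G\to[0,1]$ with $\varphi(g\inv)=\varphi(g)$, such that
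\[
\varphi\ge0.99\text{ on }X\inv X,\qquad \varphi=0\text{ off }B,\qquad |B^n|\le e^{\lambda n}|X|\quad(n\ge1).
\]
\end{defn}

Note that $X\subseteq X\inv X\subseteq B$. The basic example, by \eqref{ruzsa}, is $B=X\inv X$, $\varphi=1_B$, $\lambda=2\log K$.

Fix a $\lambda$-system until the end of \S\ref{charts}, and replace $G$ by the group generated by $B$. Let $\ell$ be word length with respect to $B$. Put
\[
\beta=100\lambda,\qquad c(x,y)=1-\varphi(x\inv y)+(\ell(x\inv y)-4)_+ .
\]
The cost $c$ is nonnegative, symmetric and left-invariant. Moreover
\begin{equation}\label{cost}
|c(x,y)-\ell(x\inv y)|\le3,\qquad c(x,y)\ge\max\bigl(1,\tfrac14\ell(x\inv y)\bigr)\ \text{ if }x\inv y\notin B .
\end{equation}
In particular $|c(x,y)-\ell(x)|\le\ell(y)+3$. We extend $c$ linearly to measures in each variable.

\begin{prop}\label{equilibrium}
There are a probability measure $\mu$ on $G$ and a constant $Z$ such that $\mu(B)\ge29/30$,
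\begin{align}
\mu(x)&=Z\inv\exp(-2\beta c(x,\mu))&&(x\in G),\label{EL}\\
\mu\{x:\ell(x)=n\}&\le e^{-20\lambda n}&&(n\ge3).\label{tail}
\end{align}
\end{prop}

\begin{proof}
For probability measures with $\ip\mu\ell<\infty$, consider
\[
\mathcal F(\mu)=\Ent(\mu)-\beta c(\mu,\mu).
\]
This is left-invariant, and its value at the uniform measure on $X$ is at least $\log|X|-\lambda$. Any $\mu$ can be translated so that $c(1,\mu)\le c(\mu,\mu)$. By \eqref{cost},
\[
\sum_ye^{-8\lambda c(1,y)}\le|B|+\sum_{n\ge2}|B^n|e^{-2\lambda n}\le e^{2\lambda}|X|.
\]
So \eqref{gibbs} gives $\mathcal F(\mu)\le\log|X|+2\lambda-92\lambda\,c(\mu,\mu)$. Hence any $\mu$ with $\mathcal F(\mu)\ge\log|X|-\lambda$ has $c(\mu,\mu)\le1/30$, and has a translate in
\[
\mathcal K=\{\mu:c(1,\mu)\le1/30\}.
\]
On $\mathcal K$ we have $\ip\mu\ell\le4$. Balls are finite, so $\mathcal K$ is compact in $\ell^1(G)$.

To see that $\mathcal F$ is upper semicontinuous on $\mathcal K$, write
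\[
\mathcal F(\mu)=\bigl(\Ent(\mu)-2\beta\ip\mu\ell\bigr)+\beta\ip{\mu\otimes\mu}h,\qquad h(x,y)=\ell(x)+\ell(y)-c(x,y).
\]
The first term is a constant minus $\KL(\mu\|\mu_0)$, where $\mu_0$ is proportional to $e^{-2\beta\ell}$. Next, $|h(x,y)|\le2\min(\ell(x),\ell(y))+3$, so $h^2\le C(1+\ell(x)\ell(y))$. Thus $\ip{\mu\otimes\mu}{h^2}$ is bounded on $\mathcal K$, and the second term is continuous by Cauchy--Schwarz.

So $\mathcal F$ attains its global maximum at some $\mu\in\mathcal K$, and $\mu(B)\ge29/30$ by \eqref{cost}. This $\mu$ has full support, because $-t\log t$ has infinite slope at $0$. Moving mass between two points shows that $\log\mu(x)+2\beta c(x,\mu)$ is constant. This is \eqref{EL}. Averaging over $\mu$, we find
\[
\log Z=\mathcal F(\mu)-\beta c(\mu,\mu)\ge\log|X|-5\lambda .
\]
If $\ell(x)=n\ge3$, then $c(x,\mu)\ge\mu(B)(n-1)/4\ge n/7$. The left side of \eqref{tail} is therefore at most $\exp(\lambda n+5\lambda-200\lambda n/7)\le e^{-20\lambda n}$.
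\end{proof}

\section{The approximate stabilizer}\label{stab}

Let $f=\sqrt\mu$, a unit vector in $\ell^2(G)$, and put
\[
\e(g)=\|gf-f\|.
\]
Then $\e(g\inv)=\e(g)$ and $\e(gh)\le\e(g)+\e(h)$. If $g\notin B^2$, then $g\inv B$ is disjoint from $B$, so $\ip{gf}f\le2/\sqrt{30}<1/2$. Thus
\begin{equation}\label{inside}
\e(g)\le1\quad\Longrightarrow\quad g\in B^2 .
\end{equation}

\subsection{Many elements almost fix $\mu$}

It is essential below that the exponent depends only logarithmically on $\delta$.

\begin{prop}\label{periods}
For $0<\delta\le1/2$ there is $T\subseteq B$ such that $\e(g)\le\delta$ for all $g\in T$, and
$|T|\ge\exp(-C\lambda^2\log(\lambda/\delta))|X|$.
\end{prop}

\begin{proof}
Choose $g$ uniformly from $X$. Given $g$, let $Y_1,Y_2,\dots$ be independent with law $g\mu$. For $N\ge0$ let $\mathbf Y=(Y_1,\dots,Y_N)$, and let $g'$ be a conditionally independent copy of $g$ given $\mathbf Y$. The law of $(g,g',\mathbf Y)$ is unchanged when $g$ and $g'$ are exchanged. Put
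\[
\bar\mu=\Ee[g\mu\mid\mathbf Y],\qquad \Delta_N=\Ee\KL(g\mu\|g'\mu).
\]
By convexity,
\begin{equation}\label{convex}
I(g;Y_{N+1}\mid\mathbf Y)=\Ee\KL(g\mu\|\bar\mu)\le\Delta_N,\qquad \Ee\KL(\bar\mu\|g\mu)\le\Delta_N,
\end{equation}
where $I$ denotes mutual information.

\claim{1} $\Delta_N\le C\lambda^2/(N+1)$.

\smallskip
By \eqref{EL}, $\log(g\mu/g'\mu)=2\beta(c(\cdot,g'\mu)-c(\cdot,g\mu))$. Since $|c(x,g\mu)-\ell(x)|\le8$ for $g\in X$, we get $\Delta_N\le32\beta$. So we may assume $N\ge4\beta$. Consider the sampling error
\[
\eta_g(x)=\frac1N\sum_{i=1}^Nc(x,Y_i)-c(x,g\mu).
\]
Then $\log(g\mu/g'\mu)=2\beta(\eta_g-\eta_{g'})$. Conditioning on $g$ shows that $\Ee\ip{g\mu}{\eta_g}=0$. Exchanging $g$ and $g'$ shows that $\Ee\ip{g\mu}{\eta_{g'}}=\Ee\ip{\bar\mu}{\eta_g}$. By \eqref{gibbs}, \eqref{convex} and Jensen's inequality, it follows that
\[
2\Delta_N=\Ee\ip{\bar\mu}{-4\beta\eta_g}\le\Delta_N+\log\Ee\ip{g\mu}{e^{-4\beta\eta_g}}.
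\]
For fixed $g$ and $x$, $\eta_g(x)$ is the average of $N$ independent centered variables $\zeta_i$ with $|\zeta_i|\le\ell(Y_i)+11$. By \eqref{tail}, $\Ee\,\zeta_i^2e^{|\zeta_i|}\le C$, so $\Ee\,e^{t\zeta_i}\le e^{Ct^2}$ for $|t|\le1$. Taking $t=-4\beta/N$ bounds the logarithm above by $C\beta^2/N$. This proves the claim.

\medskip
Take $N=\lceil C\lambda^2/\delta^2\rceil$. The claim gives $\Ee\|gf-g'f\|^2\le\Delta_N\le\delta^2/6$. With \eqref{convex} and the chain rule, it also gives
\[
I(g;\mathbf Y)\le I_0:=C\lambda^2\log(\lambda/\delta).
\]
Let $\pi$ be the conditional law of $g$ given $\mathbf Y$, and $\pi_0$ the uniform law on $X$, so that $I(g;\mathbf Y)=\Ee\KL(\pi\|\pi_0)$. By Markov's inequality there is an outcome $(\mathbf Y,g')$ for which
\[
\KL(\pi\|\pi_0)\le3I_0,\qquad \sum_g\pi(g)\|gf-g'f\|^2\le\delta^2/2.
\]
The set $X'=\{g\in X:\|gf-g'f\|\le\delta\}$ then has $\pi(X')\ge1/2$. The log-sum inequality gives $\KL(\pi\|\pi_0)\ge\frac12\log(|X|/|X'|)-\log2$. So $T=(g')\inv X'$ is as required.
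\end{proof}

\subsection{The tangent space}

Let $L$ be the self-adjoint operator on $\ell^2(G)$ with kernel $-2\beta f(x)c(x,y)f(y)$. Write $L=L_1-L_2$, where $L_1$ and $L_2$ have kernels
\[
2\beta f(x)(\varphi(x\inv y)-1)f(y),\qquad 2\beta f(x)(\ell(x\inv y)-4)_+f(y).
\]
Since $(\ell(x\inv y)-4)_+\le(\ell(x)-2)_++(\ell(y)-2)_+$, we obtain from \eqref{tail} the Hilbert--Schmidt bounds
\begin{equation}\label{HS}
\|L_1\|_\HS\le2\beta,\qquad\|L_2\|_\HS\le800\lambda e^{-30\lambda}\le1/8 .
\end{equation}

Let $r_0$ be the number of eigenvalues of $L$ that are at least $1/4$, counted with multiplicity. Then
\begin{equation}\label{rank}
r_0\le C\lambda^2,\qquad\text{and }r_0\le C\lambda\text{ if $\varphi$ is positive definite.}
\end{equation}
The first bound follows from \eqref{HS}. For the second, the kernel $2\beta f(x)\varphi(x\inv y)f(y)$ defines a positive operator of trace at most $2\beta$, which dominates $L_1$. Its quadratic form is at least $1/8$ on each of $r_0$ orthonormal vectors, so $r_0\le16\beta$.

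Choose an open subinterval of $(1/4,1/2)$, of length $1/(4r_0+4)$, containing no eigenvalue of $L$. Let $E$ be the span of the eigenvectors whose eigenvalues lie above this interval. Let $P$ be the orthogonal projection onto $E$, and $r=\dim E\le r_0$.

\begin{lem}\label{tangent}
If $\e=\e(g)\le1/\lambda$, then $g\mu\le C\mu$ pointwise, and
\[
\|(1-P)(gf-f)\|\le C\lambda^3\e^2,\qquad \|(1-P)gP\|\le C\lambda^4\e .
\]
\end{lem}

\begin{proof}
Put $v=gf-f$ and $u=\log(gf/f)$. By \eqref{EL}, and since $g\mu-\mu$ has total mass zero,
\[
u(x)=-\beta c(x,g\mu-\mu)=-\beta\sum_y\bigl(c(x,y)-\ell(x)\bigr)\,v(y)\,(f+gf)(y).
\]
By \eqref{tail} and \eqref{inside}, $\|(\ell+3)(f+gf)\|\le C$. So $|u|\le C\lambda\e\le C$ everywhere, which gives $g\mu\le C\mu$. As $v=f(e^u-1)$, we have pointwise
\[
|v|\le C\lambda\e f,\qquad|v-fu|\le C\lambda^2\e^2f .
\]
Now $g\mu-\mu=2fv+v^2$, so $fu=Lv-\beta f\,c(\cdot,v^2)$. Here $0\le c(x,v^2)\le C\lambda^2\e^2(1+\ell(x))$. Therefore $\|v-Lv\|\le C\lambda^3\e^2$. On $E^\perp$ we have $1-L\ge1/2$, and the first estimate follows.

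The kernel of $L'=gLg\inv$ is $e^{u(x)+u(y)}$ times that of $L$. Hence $\|L'-L\|_\HS\le C\lambda^2\e$. Let $(\xi_i)$ be an orthonormal eigenbasis of $L$, with eigenvalues $a_i$. Then
\[
\ip{(L'-L)g\xi_i}{\xi_j}=(a_i-a_j)\ip{g\xi_i}{\xi_j}.
\]
For $\xi_i\in E$ and $\xi_j\in E^\perp$ we have $a_i-a_j\ge1/(C\lambda^2)$. Squaring and summing over these pairs gives the second estimate.
\end{proof}

\section{Charts}\label{charts}

The next notion takes the place of the Lie model.

\begin{defn}
A \emph{chart of dimension at most $D$} on $G$, where $D\ge2$, consists of a function $|\cdot|:G\to[0,\infty)$ and a map $\Phi$ from $G$ to a normed space of dimension at most $D$, with the following properties. Write $\Omega_t=\{g:|g|\le t\}$. We require that $|1|=0$, $|g\inv|=|g|$, $|gh|\le|g|+|h|$, that $\Omega_1$ is finite, and that for $g,h\in\Omega_1$,
\begin{gather}
\tfrac14|g|\le\|\Phi(g)\|\le|g|,\label{C1}\\
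\|\Phi(gh)-\Phi(g)-\Phi(h)\|\le2|g||h|.\label{C2}
\end{gather}
\end{defn}

For $g\in G$ let $\rho(g)$ be the operator $PgP$ on $E$. Call a norm on $E$ \emph{admissible} if $\|\xi\|\le\|\xi\|_*\le32\beta\|\xi\|$. The corresponding operator norm is also written $\|\cdot\|_*$. Until \S\ref{smooth}, only the original norm will be needed.

\begin{prop}\label{chart}
Each admissible norm gives a chart of dimension at most $r^2+r+2$, with $\Omega_1\subseteq B^2$, which has the following property for some $\delta_1=\lambda^{-6}/C$. Suppose that $\emptyset\ne T'\subseteq B$, and that
\begin{equation}\label{cluster}
\e(g)\le\delta_1,\qquad\|\rho(g\inv)(\rho(h)-\rho(g))\|_*\le2^{-9}\qquad(g,h\in T').
\end{equation}
Then $B$ is covered by $e^{2\lambda}|X|/|T'|$ left translates of $\Omega_{1/64}$.
\end{prop}

\begin{proof}
By Lemma \ref{tangent} we may fix $\delta_0=\lambda^{-3}/C$ so that $\e(g)\le\delta_0$ implies $\|P(gf-f)\|\ge\e(g)/2$. Let $M=C_0\lambda^5$, with $C_0$ a sufficiently large constant. Give $E\oplus\Rr$ the norm $\|\xi\|_*+|t|$, and let $\iota(\xi,t)=\xi+tMf$. Define
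\[
\Phi(g)=P(g-1)\iota\in\operatorname{Hom}(E\oplus\Rr,E).
\]
Its operator norm is
\[
\|\Phi(g)\|=\max\bigl(\|\rho(g)-1\|_*,\ M\|P(gf-f)\|_*\bigr).
\]
Put $s(g)=\|\Phi(g)\|$ if $\e(g)\le\delta_0$, and $s(g)=\infty$ otherwise. Then $M\e(g)\le2s(g)$.

Suppose $s(g)$ and $s(h)$ are finite. We have
\begin{align*}
\Phi(gh)-\Phi(g)-\Phi(h)&=P(g-1)(h-1)\iota\\
&=(\rho(g)-1)\Phi(h)+Pg(1-P)\cdot(1-P)(h-1)\iota .
\end{align*}
The first term has norm at most $s(g)s(h)$. The operator $Pg(1-P)$ is the adjoint of $(1-P)g\inv P$. So by Lemma \ref{tangent}, the second term has norm at most
$32\beta\cdot C\lambda^4\e(g)\cdot M\e(h)\le s(g)s(h)$. Thus
\begin{equation}\label{defect}
\|\Phi(gh)-\Phi(g)-\Phi(h)\|\le2s(g)s(h).
\end{equation}
If $s(g),s(h)\le4$, then $\e(gh)\le16/M\le\delta_0$, and \eqref{defect} gives
\[
1+2s(gh)\le(1+2s(g))(1+2s(h)).
\]
It follows that
\[
|g|=\min\Bigl(2,\ \log\bigl(1+2\max(s(g),s(g\inv))\bigr)\Bigr)
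\]
is symmetric and subadditive. If $|g|\le1$, then $s(g)\le(e^{|g|}-1)/2\le|g|$, and $g\in B^2$ by \eqref{inside}. If $s(g)\le1/4$, then \eqref{defect} with $h=g\inv$ gives $s(g\inv)\le2s(g)$, and so $|g|\le4s(g)$. These facts prove \eqref{C1} and \eqref{C2}.

Now let $g,h\in T'$. Then $\e(g\inv h)\le2\delta_1$, and
\[
\rho(g\inv h)-1=\rho(g\inv)(\rho(h)-\rho(g))+Pg\inv(1-P)(h-g)P .
\]
The last term has $*$-norm at most $C\lambda^5\delta_1$. For a suitable $\delta_1=\lambda^{-6}/C$ we get $s(g\inv h)\le2^{-8}$. So $(T')\inv T'\subseteq\Omega_{1/64}$. Since $|B(T')\inv|\le e^{2\lambda}|X|$, Ruzsa's covering lemma completes the proof.
\end{proof}

\begin{cor}\label{exist}
There is a chart of dimension at most $C\lambda^4$, with $\Omega_1\subseteq B^2$, such that $B$ is covered by $\exp(C\lambda^4)$ left translates of $\Omega_{1/64}$. If $\varphi$ is positive definite, these bounds improve to $C\lambda^2$ and $\exp(C\lambda^2\log\lambda)$.
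\end{cor}

\begin{proof}
Use the original norm on $E$, and take $T$ from Proposition \ref{periods} with $\delta=\delta_1$. The $\rho(g)$ are contractions, and lie in a space of dimension $r^2$. So there is $T'\subseteq T$, with $|T'|\ge C^{-r^2}|T|$, whose image under $\rho$ has diameter at most $2^{-9}$. Then \eqref{cluster} holds, and $\exp(C\lambda^2\log\lambda+Cr^2)$ translates suffice. Now apply \eqref{rank}.
\end{proof}

\section{Nilpotence}\label{nil}

Fix any chart of dimension at most $D$. Put
\[
X_n=\Omega_{2^{-n-5}}\quad(n\ge1),\qquad H=\Omega_0,\qquad\Gamma_n=\langle X_n\rangle,\qquad\Gamma=\Gamma_1 .
\]
Then $H$ is a finite subgroup, and $X_n=H$ for large $n$, since $\Omega_1$ is finite.

\begin{lem}\label{gleason}
\begin{enumerate}
\item If $|g|,|h|\le1/32$, then $|[g,h]|\le32|g||h|$.
\item If $0<s\le t\le1/32$, then $\Omega_t$ is covered by $(17t/s)^D$ left translates of $\Omega_s$.
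\item If $|a|+|b|\le\sigma\le1/32$ and $|w|\le\sigma$, then $|b\inv wb|\le2|w|$, and
\[
\|\Phi(aw^{\pm1}b)-\Phi(ab)\mp\Phi(w)\|\le C\sigma|w|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $k=[g,h]$, so that $gh=k\cdot hg$. By \eqref{C1} and \eqref{C2},
\[
\tfrac14|k|\le\|\Phi(gh)-\Phi(hg)\|+2|k||hg|\le4|g||h|+\tfrac18|k|.
\]

(2) For $g,h\in\Omega_t$, writing $h=g(g\inv h)$ gives $\|\Phi(h)-\Phi(g)\|\ge|g\inv h|/8$. So a maximal subset of $\Omega_t$ whose distinct elements satisfy $|g\inv h|>s$ has at most $(1+16t/s)^D$ elements.

(3) Let $w'=b\inv wb=w[w\inv,b\inv]$. By (1), $|w'|\le2|w|$ and $\|\Phi(w')-\Phi(w)\|\le C\sigma|w|$. Now apply \eqref{C2} to $awb=(ab)w'$. For the other sign, use $\|\Phi(w\inv)+\Phi(w)\|\le2|w|^2$.
\end{proof}

By (1), commutators of elements of $X_n$ and $X_m$ lie in $X_{n+m}$. So each $\Gamma_n$ is normal in $\Gamma$, and $\Gamma_n/\Gamma_{n+1}$ is central in $\Gamma/\Gamma_{n+1}$. Thus $H\trianglelefteq\Gamma$, and $\Gamma/H$ is nilpotent. It remains to bound the class and to find the progression.

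\begin{prop}\label{class}
The class of $\Gamma/H$ is at most $CD\log D$. Moreover $X_1$ contains a set $\mathcal P(w_1,\dots,w_m;M_1,\dots,M_m)H$, with $w_j\in\Gamma$ and $m\le D$, of size at least $\exp(-CD^2\log D)|X_1|$.
\end{prop}

\begin{proof}
By John's theorem, the target of $\Phi$ has a Euclidean norm with $\|\cdot\|\le\|\cdot\|_2\le\sqrt D\|\cdot\|$. Put $\nu(g)=\|\Phi(g)\|_2$ for $g\in\Omega_1$, and $\nu(g)=\infty$ otherwise. On $\Omega_1$ we have $|g|/4\le\nu(g)\le\sqrt D|g|$. Let
\[
U(t)=\{g:\nu(g)<t\},\qquad\eta=1/(2D),\qquad Q=C_1D^2,\qquad\tau=Q^{-2},
\]
with $C_1$ a sufficiently large constant.

We choose $w_1,w_2,\dots$ inductively, writing $\nu_j=\nu(w_j)$ and $\nu_0=0$. Given $w_1,\dots,w_i$, let $w_{i+1}$ minimize $\nu$ among the $g$ such that
\[
0<\nu(g)<\tau,\qquad\nu(g)\ge Q\nu_i,\qquad|\ip{\Phi(g)}{\Phi(w_j)}|\le\eta\,\nu(g)\nu_j\quad(j\le i).
\]
Stop when there is no such $g$. The Gram matrix of at most $D+1$ of the unit vectors $\Phi(w_j)/\nu_j$ has all its eigenvalues at least $1/2$. So the process stops after $m\le D$ steps, and for real $n_j$,
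\begin{equation}\label{gram}
\Bigl\|\sum_jn_j\Phi(w_j)\Bigr\|_2\ge\frac{S(\mathbf n)}{\sqrt{2D}},\qquad\text{where }S(\mathbf n)=\sum_j|n_j|\nu_j .
\end{equation}
Put $\nu_{m+1}=\tau$, and note that $U(\nu_1)=H$. By Lemma \ref{gleason}(3) and the choice of $Q$,
\begin{equation}\label{insert}
\|\Phi(aw_j^{\pm1}b)-\Phi(ab)\mp\Phi(w_j)\|_2\le\eta\nu_j/10\qquad\text{if }|a|+|b|\le1/Q .
\end{equation}

\claim{1} Let $1\le i\le m$ and $Q\nu_i\le\nu(h)<\nu_{i+1}$. There are $j\le i$ and a sign such that $\nu(aw_j^{\pm1}b)<\nu(h)$ whenever $h=ab$ and $|a|+|b|\le1/Q$.

\smallskip
Since $h$ was not a candidate for $w_{i+1}$, some $j\le i$ has $|\ip{\Phi(h)}{\Phi(w_j)}|>\eta\,\nu(h)\nu_j$. As $\nu_j\le\eta\,\nu(h)$, one choice of sign gives $\|\Phi(h)\pm\Phi(w_j)\|_2\le\nu(h)-\eta\nu_j/2$. The claim follows from \eqref{insert}.

\medskip
Suppose $\Gamma_n\ne\Gamma_{n+1}$, and let $h$ minimize $\nu$ on $\Omega_1\smallsetminus\Gamma_{n+1}$. Then
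\[
2^{-n-8}\le\nu(h)\le\sqrt D\,2^{-n-5}.
\]
Claim 1 cannot apply to $h$, since both $w_j$ and $w_j^{\pm1}h$ would lie in $\Gamma_{n+1}$. So $\nu(h)$ lies in $[\tau,\sqrt D]$ or in one of the intervals $[\nu_i,Q\nu_i]$. Each of these $m+1$ intervals accounts for at most $C\log Q$ values of $n$. This bounds the class.

For $\mathbf n\in\Zz^m$ write $w^{\mathbf n}=w_1^{n_1}\cdots w_m^{n_m}$. If $S(\mathbf n),S(\mathbf n')\le1/(8Q)$, we can pass from $\mathbf n$ to $\mathbf n'$ by monotone unit steps, applying \eqref{insert} at each step. Together with \eqref{gram} and Lemma \ref{gleason}(3), this gives
\begin{equation}\label{proper}
\|\Phi(w^{\mathbf n})-\Phi(w^{\mathbf n'})\|_2\ge\frac{S(\mathbf n-\mathbf n')}{2\sqrt D},\qquad|(w^{\mathbf n'})\inv w^{\mathbf n}|\le8S(\mathbf n-\mathbf n').
\end{equation}
Let $M_j=\lfloor\tau/\nu_j\rfloor$, and let $\mathcal P$ be the corresponding progression. Then $\mathcal PH\subseteq\Omega_{4D\tau}\subseteq X_1$. By \eqref{C2}, $\Phi$ is constant on the left cosets of $H$ in $\Omega_1$. So by \eqref{proper} the cosets $w^{\mathbf n}H$ with $|n_j|\le M_j$ are distinct, and
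\begin{equation}\label{size}
|\mathcal PH|\ge|H|\prod_{j=1}^m\tau/\nu_j .
\end{equation}

\claim{2} $|U(\nu_{i+1})|\le Q^{CD}(\nu_{i+1}/\nu_i)^i\,|U(\nu_i)|$ for $1\le i\le m$.

\smallskip
Let $t=\nu_{i+1}$ and $g\in U(t)$. Among the $\mathbf n\in\Zz^i$ with $S(\mathbf n)\le17Dt$, choose one minimizing $\nu(h)$, where $h=(w^{\mathbf n})\inv g$. Then $\nu(h)<t$, so $|w^{\mathbf n}|\le8t$, and \eqref{proper} gives $S(\mathbf n)\le16Dt$. We are therefore free to change any $n_j$, $j\le i$, by $\pm1$. Such a change inserts $w_j^{\mp1}$ into $h$, so Claim 1 forces $\nu(h)<Q\nu_i$.

Round each $n_j$ towards zero to a multiple $n_j'$ of $\lceil\nu_i/\nu_j\rceil$. There are at most $(33Dt/\nu_i)^i$ possibilities for $\mathbf n'$. Since $S(\mathbf n-\mathbf n')\le D\nu_i$, we have $g\in w^{\mathbf n'}\Omega_{5Q\nu_i}$ by \eqref{proper}. By Lemma \ref{gleason}(2), $\Omega_{5Q\nu_i}$ is covered by $Q^{CD}$ translates of $\Omega_{\nu_i/(2\sqrt D)}\subseteq U(\nu_i)$. This proves the claim.

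\medskip
Multiplying these inequalities and using \eqref{size}, we get $|U(\tau)|\le Q^{CD^2}|\mathcal PH|$. Finally, $|X_1|\le Q^{CD}|U(\tau)|$ by Lemma \ref{gleason}(2).
\end{proof}

\begin{proof}[Proof of Theorems \ref{chain} and \ref{four}]
A left translation of $X$ changes neither $X\inv X$ nor the hypothesis, so assume $1\in X$. Apply Corollary \ref{exist} with $B=X\inv X$, $\varphi=1_B$ and $\lambda=2\log K$. We obtain a chart with $D\le C\log^4K$, such that $X_1\subseteq B^2$ and $B$ is covered by $\exp(C\log^4K)$ left translates of $X_1$. By symmetry, as many right translates suffice. Conversely $|X_1X\inv|\le K^4|X|$ by \eqref{ruzsa}, so $K^4$ translates of $B$ cover $X_1$, on either side.

Clauses (1) and (2) of Theorem \ref{chain} are immediate, and (3) and (4) follow from Lemma \ref{gleason}. Since $X\subseteq B$ and $|X_1|\ge\exp(-C\log^4K)|X|$, Theorem \ref{four} follows from Proposition \ref{class}.
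\end{proof}

\begin{proof}[Proof of Corollary \ref{exponent}]
Use the same chart. Let $|g|\le1/(64m)$, and let $k\le m$ be the order of $g$. By \eqref{C1} and \eqref{C2},
\[
\tfrac14k|g|\le\|\Phi(g^k)-k\Phi(g)\|\le k(k-1)|g|^2 .
\]
This forces $|g|=0$. Hence $\Omega_{1/(64m)}=H$, and $(17m)^D$ left cosets of $H$ cover $X_1$.
\end{proof}

\begin{example}\label{lower}
Let $G=\Zz^n\rtimes S_n$ and $X=\{(v,\sigma):\|v\|_\infty\le n!\}$. We may take $K=3^n$. Suppose that fewer than $n!$ cosets of a finite-by-nilpotent group $\Gamma$ cover $X$. Then $\Gamma$ contains a nonzero multiple of each basis vector, so $\Gamma\cap\Zz^n$ has rank $n$. Each element of $\Gamma$ acts on this lattice unipotently and with finite order, hence trivially. So $\Gamma\le\Zz^n$, and $X$ meets at least $n!$ of its cosets, a contradiction. Thus $n!\ge K^{(\log\log K)/C}$ cosets are needed.
\end{example}

\section{Lowering the exponent}\label{smooth}

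The exponent $4$ arose from the $r^2$ entries of $\rho(g)$. When $\varphi$ is a long convolution, $\rho(g)$ can instead be estimated from about $\lambda^2$ samples, each costing a factor $e^{C\lambda}$.

We use the matrix Bernstein inequality \cite[Theorem 1.6]{Tr}. Let $W_i$ be independent centered random $r\times r$ matrices with $\|W_i\|\le b$, such that $\sum\Ee W_iW_i^*$ and $\sum\Ee W_i^*W_i$ have norm at most $\sigma^2$. Then
\[
\Pp\Bigl(\Bigl\|\sum W_i\Bigr\|\ge t\Bigr)\le2r\exp\Bigl(-\frac{t^2/2}{\sigma^2+bt/3}\Bigr).
\]

\begin{proof}[Proof of Theorem \ref{three}]
Assume $1\in X$. Put
\[
A=X\inv X,\qquad k=\lceil C_2\log\log K\rceil,\qquad B=A^{4k+1},\qquad\lambda=10k\log K,
\]
where the constant $C_2$ is large enough that $2^{k-1}\ge(32\beta)^2$. Let $U,U_i,U_i'$ be independent and uniform on $A$. For $0\le j\le k$ define
\[
\varphi_j(x,y)=\Pp\bigl((xU_1\cdots U_{k-j})\inv\,yU_1'\cdots U_k'\in A^{2k+1}\bigr),\qquad\varphi(g)=\varphi_0(1,g).
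\]
The function $\varphi$ is symmetric, equals $1$ on $A$, and vanishes off $B$. By \eqref{ruzsa}, $(X,B,\varphi)$ is a $\lambda$-system. We use the notation of \S\S\ref{measure}--\ref{charts} for this system.

For $\xi\in E$ put
\[
\psi_j^\xi(x)=32\beta\sum_y(\varphi_j(x,y)-1)f(y)\xi(y).
\]
Then $|\psi_j^\xi|\le32\beta\|\xi\|$, and $\psi_j^\xi(x)=\Ee\,\psi_{j+1}^\xi(xU)$ for $j<k$. Also $f\psi_0^\xi=16L_1\xi$, which has norm at least $2\|\xi\|$ by \eqref{HS} and the choice of $E$.

Choose $J\in\{0,\dots,k-1\}$ with $\Pp(J=j)$ proportional to $2^{-j}$. Choose $Y_0$ with law $\mu$, and put $Y=Y_0U_1\cdots U_J$, all choices being independent. The formula
\[
\ip\xi{\xi'}_*=\Ee\,\psi_J^\xi(Y)\psi_J^{\xi'}(Y)
\]
defines an inner product on $E$. Its norm is admissible, since $\Pp(J=0)\ge1/2$. Shifting the index by one, we find
\begin{equation}\label{shift}
\Ee\,\psi_{J+1}^\xi(YU)^2\le2\|\xi\|_*^2+2^{1-k}(32\beta)^2\|\xi\|^2\le3\|\xi\|_*^2 .
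\end{equation}

Let $\e(g)\le\delta\le\delta_1$. Define a random operator $S$ on $E$, of rank at most one, by
\[
\ip{S\xi}{\xi'}_*=\psi_{J+1}^\xi(g\inv YU)\,\psi_J^{\xi'}(Y).
\]

\claim{1} With norms and adjoints taken for $\ip\cdot\cdot_*$,
\[
\|S\|_*,\ \|\Ee SS^*\|_*,\ \|\Ee S^*S\|_*\le C\lambda^2,\qquad\|\Ee S-\rho(g)\|_*\le C\lambda^5\delta,\qquad\|\rho(g)\|_*\le C .
\]

Write $\ip{S\xi}{\xi'}_*=\ip a\xi_*\ip b{\xi'}_*$, for random vectors $a,b$ of $*$-norm at most $32\beta$. By definition $\Ee\ip b\xi_*^2=\|\xi\|_*^2$. Since $g\inv\mu\le C\mu$, \eqref{shift} gives $\Ee\ip a\xi_*^2\le C\|\xi\|_*^2$. The first three bounds follow, and so does $\|\Ee S\|_*\le C$. Next, averaging over $U$ gives
\[
\ip{\Ee S\,\xi}{\xi'}_*=\Ee\,\psi_J^\xi(g\inv Y)\psi_J^{\xi'}(Y).
\]
By left-invariance of $\varphi_j$,
\[
\psi_j^\xi(g\inv x)=32\beta\sum_y(\varphi_j(x,y)-1)\,(gf)(y)\,(g\xi)(y).
\]
This differs from $\psi_j^{\rho(g)\xi}(x)$ by at most $32\beta(\delta\|\xi\|+\|(1-P)g\xi\|)$, which is at most $C\lambda^5\delta\|\xi\|$ by Lemma \ref{tangent}. The remaining two bounds follow.

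\medskip
Let $t>0$ be a small absolute constant. Choose $\delta=\lambda^{-6}/C\le\delta_1$ so that the error $C\lambda^5\delta$ in Claim 1 is at most $t$. Take $T$ from Proposition \ref{periods}. Let $(J^{(i)},Y^{(i)},U^{(i)})$, for $i\le N=\lceil C\lambda^2\log\lambda\rceil$, be independent copies of $(J,Y,U)$. For $g\in T$ let $\bar S_g$ be the average of the resulting copies of $S$.

Call the sample \emph{good for $g$} if $\|\bar S_g-\rho(g)\|_*\le2t$ and all $Y^{(i)}$ lie in $B^{n_0}$, where $n_0$ is a large absolute constant. By the Bernstein inequality and \eqref{tail}, this has probability at least $1/2$ for each $g\in T$. We may therefore fix the $J^{(i)}$ and $Y^{(i)}$ so that at least half of the pairs $(g,(U^{(i)})_{i\le N})$ are good. There are then at least $\frac12|T||A|^N$ good pairs.

To a good pair associate the tuple $(g\inv Y^{(i)}U^{(i)})_{i\le N}$. Its entries lie in $B^{n_0+2}$, and together with $g$ it determines the pair. Since $|A|\ge|X|$, some tuple arises from every $g$ in a set $T'\subseteq T$ with
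\[
|T'|\ge\tfrac12e^{-(n_0+2)\lambda N}|T|\ge\exp(-C\lambda^3\log\lambda)|X|.
\]
The tuple determines $\bar S_g$. Hence $\|\rho(h)-\rho(g)\|_*\le4t$ for $g,h\in T'$. Since $\|\rho(g\inv)\|_*\le C$ by Claim 1, condition \eqref{cluster} holds when $t$ is small enough.

Proposition \ref{chart} now gives a chart of dimension at most $C\lambda^4$, with $\Omega_1\subseteq A^{8k+2}$, such that $\exp(C\lambda^3\log\lambda)$ left translates of $\Omega_{1/64}$ cover $X$. Apply Proposition \ref{class}, and recall that $\lambda\le C\log K\,\log\log K$.
\end{proof}

\section{Groups of slow growth}\label{slow}

Slow growth over a range of scales supplies an almost invariant set. This lets us take $\varphi$ positive definite.

\begin{proof}[Proof of Theorem \ref{growth}]
Let $q=3\lceil C_3d^2\rceil$, with $C_3$ a large constant, and let $\lambda=5d\log q$. Put $J=\lfloor\log n/(4\log q)\rfloor$. By the hypothesis on $n$, we have $J\ge\log n/(5\log q)$. The radii $\lceil n^{1/4}\rceil q^j$, for $0\le j\le J$, are at most $2\sqrt n$. By the pigeonhole principle there is $m$ with
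\[
n^{1/4}\le m,\qquad qm\le2\sqrt n,\qquad|S^{qm}|\le n^{d/J}|S^m|\le e^\lambda|S^m|.
\]
Let $X=S^m$ and $B=S^{qm/3}$. Applying \eqref{ruzsa} to $B$ gives $|B^j|\le e^{\lambda(j-1)}|B|\le e^{\lambda j}|X|$ for all $j\ge1$.

Consider the balls $F_i=S^{(2i+1)m}$, for $0\le i\le\lceil200\lambda\rceil$. If $C_3$ is large, they all satisfy $F_i^2\subseteq B$. Two consecutive ones satisfy $|F_{i+1}|\le e^{1/200}|F_i|\le1.01|F_i|$. The function
\[
\varphi(g)=|gF_i\cap F_i|/|F_i|
\]
is positive definite and vanishes off $B$. It is at least $0.99$ on $X\inv X$, because $gF_i\subseteq F_{i+1}$ there. So $(X,B,\varphi)$ is a $\lambda$-system.

By Corollary \ref{exist} and Proposition \ref{class}, there are $H\trianglelefteq\Gamma$ with $H\subseteq S^{qm}$ such that $\Gamma/H$ is nilpotent of class at most $C\lambda^2\log\lambda$, and $B$ meets $R\le\exp(C\lambda^2\log\lambda)$ left cosets of $\Gamma$. Here $\lambda^2\log\lambda\le Cd^2\log^3d$. Taking the constant in the hypothesis large enough, we have $R\le n^{1/4}\le m$. The sets $S^j\Gamma$ increase strictly until they exhaust $G$, and $S^R\subseteq B$. So $S^R\Gamma=G$ and $[G:\Gamma]\le R$.

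Thus $H$ has at most $R$ conjugates, each contained in $S^{qm+2R}$. Let $N$ be the normal subgroup they generate. We argue as in Dietzmann's lemma. Write an element of $N$ as a shortest possible product of elements of these conjugates. If two factors $h,h'$ came from the same conjugate, the identity $huh'=(hh')((h')\inv uh')$ would give a shorter product. So there are at most $R$ factors, and
\[
N\subseteq S^{R(qm+2R)}\subseteq S^n .
\]
The group $\Gamma N/N$ is the required nilpotent subgroup of $G/N$. Finally, the centralizer of $N$ in $\Gamma N$ has finite index in $G$. It is a central extension of a nilpotent group, and so is nilpotent.
\end{proof}

\end{document}
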